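\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}

\title[Effective partial $C^0$-estimates]
{Effective partial $C^0$-estimates for polarized K\"ahler manifolds and Fano cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

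\begin{abstract}
We prove an effective partial $C^0$-estimate under a lower bound on Ricci curvature.
If the unit ball at a point of a polarized K\"ahler $n$-fold has volume at least $\kappa\le 1/2$,
then for some $k\le\kappa^{-C(n)}$ the $k$-th Bergman density at that point is at least half of
its Euclidean value. The constant $C(n)$ is computable, and the proof uses no Gromov--Hausdorff
limits. We prove the corresponding estimate on K\"ahler cones with arbitrary Reeb vector.
It follows that the cone over a Sasaki--Einstein manifold has a set of generators whose number
and weights are polynomially bounded in the inverse volume.
\end{abstract}

\maketitle

\section{Introduction}

Local K-stability theory attaches to every klt singularity a K-polystable log Fano cone
\cite{XZ25,LWX21}. The various notions of K-polystability for such cones agree by \cite{Wan25},
and for isolated Gorenstein singularities they characterize the cones over Sasaki--Einstein
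manifolds \cite{CS19}. By \cite{XZ24}, the cones of fixed dimension whose volume is bounded
below form a bounded family. It is natural to ask for a quantitative statement. How large must
the weights be before the holomorphic functions detect every point of the cone, and how large
are these functions at a given point?

In the global setting this is the problem of the {\it partial $C^0$-estimate}. Let $(X,\omega)$ be
a K\"ahler manifold of dimension $n$, and let $(L,h)$ be a Hermitian holomorphic line bundle with
curvature $\omega$. The Bergman density is
\[
\rho_k(p):=\sup\Big\{|s(p)|^2\ \Big|\ s\in H^0(X,L^k),\ \int_X|s|^2\,\frac{\omega^n}{n!}\le1\Big\}.
\]
On $\IC^n$ it equals $(k/2\pi)^n$. Tian \cite{Tia90,Tia91} conjectured that for Fano manifolds with
a positive lower bound on Ricci curvature, $\rho_k$ is uniformly bounded below for a bounded $k$.
Donaldson and Sun \cite{DS14} proved this estimate for non-collapsed polarized manifolds with
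bounded Ricci curvature; see also \cite{Tia13}. Further cases were obtained in \cite{Sze16,CW20},
and Liu and Sz\'ekelyhidi \cite{LS22} showed that a lower bound on Ricci curvature suffices.
Refinements are given in \cite{Zha21,Zho24}. In general dimension these proofs argue by
contradiction and use the structure of limit spaces, so they give no value for $k$ or for the lower
bound. To our knowledge, no effective estimate was known in general dimension, even for
K\"ahler--Einstein metrics.

In this paper we prove an effective estimate, with polynomial dependence on the volume.
Throughout, $C$ and $c$ denote positive constants which {\it can be computed from $n$ alone}.

\begin{thm}\label{thm:main}
Let $(X,\omega)$ be a complete K\"ahler manifold of dimension $n$ with $\Ric(\omega)\ge-\omega$, and let
$(L,h)$ be a Hermitian holomorphic line bundle with curvature $\omega$. Let $p\in X$ and
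$0<\kappa\le\frac12$ satisfy $\Vol B(p,1)\ge\kappa$. Then there is a positive integer
$m\le C/\kappa$ such that, for every $0<\delta\le\frac12$, the set
\[
Z_\delta:=\Big\{j\ge1\ \Big|\ \rho_{jm}(p)<(1-\delta)\Big(\frac{jm}{2\pi}\Big)^n\Big\}
\]
satisfies
\begin{equation}\label{eq:main}
\sum_{j\in Z_\delta}\frac1j\ \le\ C\,\delta^{-2n-2}\log\frac1\kappa .
\end{equation}
In particular, $\rho_k(p)\ge\frac12(k/2\pi)^n$ for some positive integer $k\le\kappa^{-C}$.
\end{thm}

No bound on the diameter or the total volume is assumed. Donaldson and Sun conjectured
in \cite[Section 5]{DS14} two-sided bounds for $\rho_k$, with this Euclidean lower bound, for all large
multiples $k$ of an explicit integer. Zhou \cite{Zho24} disproved their conjecture.
Theorem \ref{thm:main} shows that at each point the Euclidean lower bound does hold for the
multiples of $m$ outside a set of controlled logarithmic size.

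If the same $k$ is to be used at every point, we obtain the estimate in its usual form.

\begin{cor}\label{cor:uniform}
In Theorem \ref{thm:main}, assume that $\Vol B(x,1)\ge\kappa$ for all $x\in X$. Then
\[
\inf_X\rho_k\ \ge\ \exp(-\kappa^{-C})\,k^n
\]
for every $k\ge\kappa^{-C}$ which is divisible by all positive integers up to $C/\kappa$.
This applies with $\kappa=c\,\tau^n$ and $L=-K_X$ to any Fano manifold $X$ and any K\"ahler form
$\omega\in2\pi c_1(X)$ with $\Ric(\omega)\ge\tau\omega$, where $0<\tau\le1$.
\end{cor}

We return to cones. Let $S$ be a closed connected Sasaki manifold of dimension $2n-1\ge3$, with
possibly irregular Reeb vector. Its cone is a normal affine variety $\Spec R$, and
$R=\bigoplus_{\lam\ge0}R_\lam$, where $R_\lam$ consists of the holomorphic functions which are
homogeneous of degree $\lam$ in the radius (see \cite{vC11,DS17}). We call $\lam$ the {\it weight}.
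Choose an $L^2(S)$-orthonormal basis $\{\phi_i\}$ of $R_\lam$ and set
\[
\Pi_\lam:=\sum_i|\phi_i|^2,\qquad \theta:=\frac{\Vol(S)}{\Vol(S^{2n-1})}.
\]
If $S$ is Sasaki--Einstein, then $n^n\theta$ is the normalized volume of the vertex.

\begin{thm}\label{thm:cone}
Assume that $\Ric_S\ge 2n-2$. For every $p\in S$ there is a positive integer $K\le(2/\theta)^C$ such that
\[
\sum_{K/4\le\lam\le2K}\Pi_\lam(p)\ \ge\ c\,K^n .
\]
\end{thm}

\begin{cor}\label{cor:generation}
If $S$ is Sasaki--Einstein, then $R$ is generated by at most $(2/\theta)^C$ homogeneous elements,
each of weight at most $(2/\theta)^C$.
\end{cor}

A positive power of $\theta^{-1}$ is necessary. The quotient of $\IC^n$ by the scalar action of the $r$-th
roots of unity has $\theta=1/r$, and it has no non-constant homogeneous function of weight less than $r$.
We have not optimized $C$. We also do not treat cones with non-isolated singularities or with boundary,
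which are included in the qualitative theorem of \cite{XZ24}.

We outline the proof of Theorem \ref{thm:main}. As in \cite{DS14}, we make a power of $L$ almost flat
at a suitable scale, find an almost parallel section, and correct it by H\"ormander's theorem.
In \cite{DS14} the almost parallel section is constructed on the regular part of a tangent cone.
Here it is constructed directly on $X$.

Let $e^{-f}$ be the heat kernel at $p$ at a time close to $1/2k$. The entropy formula of Perelman
and Ni \cite{Per02,Ni04} shows that $\Hess f$ is close to $kg$ in $L^2(e^{-f})$ at most scales. This
use of entropy to detect conical scales is familiar from \cite{CJN21}. At such a scale, the metric
$he^{f/k}$ makes all of $L,L^2,\dots,L^k$ almost flat in $L^2$.

The main new point is a gap theorem with absolute constants (Theorem \ref{thm:gap}). If one of these
bundles has a roughly parallel section of roughly unit length, then it has one whose error is as
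small as the curvature. Hence errors do not accumulate under tensor products, and it is enough to
find such a section for one small power $L^m$. We obtain it from volume comparison on the circle
bundle of $L$ (Theorem \ref{thm:seed}). This step is modelled on the bounds for fundamental groups
in terms of the inverse volume in \cite{And90,XZ21}.

Section \ref{sec:prelim} collects standard estimates for heat kernels and holomorphic sections.
In Section \ref{sec:entropy} we count the scales which are not conical.
In Section \ref{sec:flat} we construct almost parallel sections.
The results stated above are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We write $g$ for the Riemannian metric, $\omega=g(J\cdot,\cdot)$, $dV=\omega^n/n!$ and
$\Delta=\operatorname{div}\nabla$. A Hermitian metric locally given by $e^{-\varphi}$ has curvature
$\ddb\varphi$. Tensors carry the Hilbert--Schmidt norm, except that for a bundle-valued $1$-form
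$\beta$ we put $|d\beta|^2=\frac12\sum_{a,b}|\nabla_a\beta_b-\nabla_b\beta_a|^2$.
Manifolds are connected. The values of $C$ and $c$ may change from line to line.

\subsection{Manifolds and cones}

We treat two cases at the same time.
\begin{enumerate}
\item[(A)] $M=X$, and $L,h,p,\kappa$ are as in Theorem \ref{thm:main}.
\item[(B)] $M=\IR_{>0}\times S$ is the cone of Theorem \ref{thm:cone} without its vertex, with radius $r$
and K\"ahler form $\ddb(r^2/2)$. The bundle $L$ is trivial, $h=e^{-r^2/2}$, $p\in S=\{r=1\}$, and
$\kappa=\min\{\frac12,\theta\pi^n/n!\}$.
\end{enumerate}
In case (B) we have $\Ric\ge0$, and the completion of $M$ is an ${\rm RCD}(0,2n)$ space \cite{Ket15}.
Put $d=d(p,\cdot)$ and $V(s)=\Vol B(p,s)$. In both cases Bishop--Gromov comparison gives
\begin{equation}\label{eq:BG}
c\,\kappa s^{2n}\le V(s)\le Cs^{2n},\qquad V(s')\ge c\,(s'/s)^{2n}V(s)\qquad(0<s'\le s\le\pi).
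\end{equation}

\begin{lem}\label{lem:cutoff}
There is an increasing sequence $\chi_i\in C_c^\infty(M,[0,1])$, eventually equal to $1$ on each
compact set, with the following properties. In case (A), $|\nabla\chi_i|+|\Delta\chi_i|$ is uniformly
bounded. In case (B) it is uniformly bounded on $\{r\ge1\}$, and
\[
\int_{r\le1}\big(|\nabla\chi_i|^4+|\Delta\chi_i|\big)\,dV\to0 .
\]
\end{lem}

\begin{proof}
At infinity we cut off using an exhaustion function with bounded gradient and Laplacian. In case (A)
one exists by \cite[Chapter I, Theorem 4.2]{SY94}, and in case (B) we use $r$. Near the vertex we use a
fixed function of $\log r/\log a$ which changes from $0$ to $1$ on $\{a^2\le r\le a\}$. Its gradient is
$O(r^{-1}|\log a|^{-1})$ and its Laplacian is $O(r^{-2}|\log a|^{-1})$. Since $2n\ge4$, the integrals
tend to zero as $a\to0$.
\end{proof}

\subsection{Heat kernels}

Let $H_t$ be the heat kernel of $\partial_t-\Delta$ with pole at $p$. We set
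\[
f_t:=-\log H_t,\qquad d\nu_t:=H_t\,dV .
\]

\begin{thm}\label{thm:heat}
For $0<t\le1$, the measure $\nu_t$ is a probability measure, and the following hold.
\begin{enumerate}
\item $c\,V(\sqrt t)^{-1}e^{-Cd^2/t}\le H_t\le C\,V(\sqrt t)^{-1}e^{-d^2/5t}$.
\item $t|\nabla f_t|^2\le C(1+d^2/t)$.
\item $\Var_{\nu_t}(\varphi)\le7t\int|\nabla\varphi|^2d\nu_t$ for every bounded $\varphi\in W^{1,2}(\nu_t)$.
\item $H_t(p)\ge(1-Ct)(4\pi t)^{-n}$.
\end{enumerate}
\end{thm}

These facts are known. Part (1) is due to Li and Yau \cite{LY86}; for case (B) see \cite{JLZ16}.
Hamilton's estimate states that a solution $0<w\le A$ of the heat equation satisfies
$s|\nabla\log w|^2\le(1+2s)\log(A/w)$ at time $s$; see \cite{Kot07} in case (A) and \cite{JZ16}
in case (B). Applied to $w=H_{t/2+s}$, together with (1), it gives (2).
Part (3) is the local Poincar\'e inequality, whose constant is $e^{2t}-1\le 7t$; see
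\cite[Theorem 4.7.2]{BGL14} and \cite{AGS15}. It extends to the stated class of functions by
Lemma \ref{lem:cutoff}. In case (A), part (4) is the comparison with hyperbolic space \cite{CY81}.
In case (B), $t^nH_t(p)$ is non-decreasing by the Li--Yau inequality \cite{Jia15}, and it tends to
$(4\pi)^{-n}$ as $t\to0$.

Summing over annuli and using (1), (2) and volume comparison, we get
\begin{equation}\label{eq:moments}
\int\Big(\frac{d^4}{t^2}+t|\nabla f_t|^2\Big)d\nu_t\le C,\qquad
\Big|\int f_t\,d\nu_t-\log V(\sqrt t)\Big|\le C\qquad(0<t\le1).
\end{equation}

\subsection{Holomorphic sections}

The next lemma is a local form of \cite[Proposition 2.1]{DS14}. In case (B) we allow $k$ to be real.

\begin{lem}\label{lem:moser}
Let $k\ge1$ and let $s$ be a holomorphic section of $L^k$. On $B(p,k^{-1/2}/20)$ we have
\[
|s|^2+k^{-1}|\nabla s|^2\le\frac{C}{V(k^{-1/2})}\int_{B(p,k^{-1/2})}|s|^2dV .
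\]
In particular, $\rho_k(p)\le C\kappa^{-1}k^n$.
\end{lem}

\begin{proof}
Rescale $g$ to $kg$. Then $\nabla^*\nabla s=ns$. The curvature of $L^k$ is parallel and the Ricci
curvature is at least $-1$, so the Bochner formula gives $\Delta|s|\ge-C|s|$ and
$\Delta|\nabla s|\ge-C|\nabla s|$ weakly. Apply the Caccioppoli inequality and the mean value
inequality for subsolutions \cite{SC92} on balls contained in $B(p,\frac12)$, and use \eqref{eq:BG}.
\end{proof}

In both cases $M$ carries some complete K\"ahler metric, and $L^k\otimes K_M^{-1}$ has curvature at
least $(k-1)\omega$. H\"ormander's estimate, in the form of \cite[Th\'eor\`eme 4.1]{Dem82}, therefore
gives the following.

\begin{thm}\label{thm:hormander}
Let $k\ge2$ and let $\alpha$ be a $\bar\partial$-closed square integrable $(0,1)$-form with values in $L^k$.
Then $\alpha=\bar\partial v$ for some $v$ with $\int|v|^2dV\le Ck^{-1}\int|\alpha|^2dV$.
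\end{thm}

\section{Conical scales}\label{sec:entropy}

We measure the failure of $M$ to be conical at $p$ at the scale $\sqrt t$ by
\[
e(t):=\int|2t\Hess f_t-g|^2\,d\nu_t .
\]
The following is an integrated form of the entropy formula of \cite{Ni04}. We include the proof in
order to cover case (B).

\begin{lem}\label{lem:entropy}
We have $\displaystyle\int_0^1e(t)\,\frac{dt}t\le2\log\frac1\kappa+C$.
\end{lem}

\begin{proof}
Put $N(t)=\int f_t\,d\nu_t$ and $I(t)=\int|\nabla f_t|^2d\nu_t$. On $M$ we have the pointwise identities
\begin{align*}
(\partial_t-\Delta)(Hf)&=H|\nabla f|^2,\\
(\partial_t-\Delta)(H|\nabla f|^2)&=-2H\big(|\Hess f|^2+\Ric(\nabla f,\nabla f)\big),\\
\Delta H&=H\big(|\nabla f|^2-\Delta f\big).
\end{align*}
Integrate them against $\chi_i$. By Theorem \ref{thm:heat}, the functions $H$, $Hf$ and $H|\nabla f|^2$ are
bounded and have Gaussian decay, locally uniformly in $t>0$. So the terms containing $\Delta\chi_i$ tend to
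zero. Since $\Ric+g\ge0$, monotone convergence applies to the second identity after adding
$-2H|\nabla f|^2$ to both sides. It follows that $N$ and $I$ are locally absolutely continuous, and that for
almost every $t$,
\[
N'=I,\qquad 2\int|\Hess f_t|^2d\nu_t\le-I'+2I,\qquad\int\Delta f_t\,d\nu_t=I .
\]
Expanding the square and using $|g|^2=2n$, we obtain
\[
\frac{e(t)}t\le-2tI'+4tI-4I+\frac{2n}t=-2\big(tI+N-n\log t\big)'+4tI .
\]
By \eqref{eq:BG} and \eqref{eq:moments}, we have $0\le tI\le C$ and
$\log\kappa-C\le N-n\log t\le C$. Now integrate over $[a,1]$ and let $a\to0$.
\end{proof}

\section{Almost parallel sections}\label{sec:flat}

\subsection{A gap theorem}\label{sec:gap}

This subsection uses no complex structure, and its constants do not depend on the dimension.
Let $(M,\gamma)$ be a Riemannian manifold, not necessarily complete. Let $f$ be a smooth function, and
let $\nu$ be a probability measure proportional to $e^{-f}dV_\gamma$. We write $\|\cdot\|$ for the norm of
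$L^2(\nu)$, and we take adjoints with respect to $\nu$. Fix $0<\vep\le10^{-4}$ and assume:
\begin{enumerate}
\item[(G1)] $\Ric\ge-\vep\gamma$ and $\|\Hess f-\gamma\|\le\vep$;
\item[(G2)] $\Var_\nu(\varphi)\le7\|\nabla\varphi\|^2$ for every bounded $\varphi\in W^{1,2}(\nu)$;
\item[(G3)] there are $\chi_i\in C_c^\infty(M,[0,1])$ with $\chi_i\to1$ pointwise and $\int|\nabla\chi_i|^4d\nu\to0$.
\end{enumerate}

\begin{defi}\rm
For a Hermitian line bundle $E$ on $M$ with a unitary connection, we define
\[
q(E):=\inf\Big\{\|\nabla u\|+\big\|1-|u|\big\|\ \Big|\ u\in W^{1,2}(\nu;E),\ |u|\le1\Big\}.
\]
We denote the curvature tensor by $F_E$ and put $\CL=\nabla^*\nabla$.
\end{defi}

The Leibniz rule and the inequality $1-ab\le(1-a)+(1-b)$ for $a,b\in[0,1]$ give
\begin{equation}\label{eq:subadd}
q(E\otimes E')\le q(E)+q(E').
\end{equation}

If $E$ is flat and $\Ric+\Hess f\ge\gamma$, the classical argument of Lichnerowicz and Bakry--\'Emery
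shows that $\CL$ has no spectrum in $(0,1)$. Our hypotheses hold only in $L^2$. The next lemma shows that
the argument survives for {\it bounded} sections, because their gradients can be controlled in $L^4$.

\begin{lem}\label{lem:bochner}
Assume that $\|F_E\|\le\vep$. Every smooth section $u$ with $|u|\le1$ and $\CL u\in L^2(\nu)$ satisfies
\[
\|\nabla u\|^2\le4\|\CL u\|^2+20\vep^2 .
\]
\end{lem}

\begin{proof}
Let $\chi=\chi_i$, where $i$ is so large that $a:=\|\nabla\chi\|_{L^4(\nu)}$ satisfies $16a^2\le\vep$. Put
\[
\alpha=\nabla u,\qquad\beta=\chi^2\alpha,\qquad B=\big\|\chi^2|\alpha|^2\big\| .
\]
All integrations by parts below involve compactly supported forms. First, as in the
Gagliardo--Nirenberg inequality,
\[
B^2=\int\big\langle|\beta|^2\alpha,\nabla u\big\rangle\,d\nu
\le\int\big(|\beta|^2|\CL u|+2|\beta||\nabla\beta||\alpha|\big)\,d\nu .
\]
Since $|\beta|^2\le|\beta||\alpha|=\chi^2|\alpha|^2$, this gives
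\begin{equation}\label{eq:GN}
B\le\|\CL u\|+2\|\nabla\beta\| .
\end{equation}

Next, the weighted Weitzenb\"ock formula for $E$-valued $1$-forms gives
\begin{equation}\label{eq:weitz}
\|\nabla\beta\|^2+\int(\Ric+\Hess f)(\beta,\beta)\,d\nu
\le\|d\beta\|^2+\|d^*\beta\|^2+\int|F_E||\beta|^2d\nu .
\end{equation}
We have
\[
d\beta=\chi^2F_Eu+2\chi\,d\chi\wedge\alpha,\qquad d^*\beta=\chi^2\CL u-2\chi\,\alpha(\nabla\chi).
\]
By H\"older's inequality, the last term in each formula has $L^2$-norm at most $2aB^{1/2}$. Hence
\[
\|d\beta\|^2+\|d^*\beta\|^2\le2\vep^2+2\|\CL u\|^2+16a^2B .
\]
Moreover $\int(|\Hess f-\gamma|+|F_E|)|\beta|^2d\nu\le2\vep B$. So \eqref{eq:weitz} and (G1) imply
\[
\|\nabla\beta\|^2+(1-\vep)\|\beta\|^2\le2\vep^2+2\|\CL u\|^2+3\vep B .
\]
By \eqref{eq:GN},
\[
3\vep B\le3\vep\|\CL u\|+6\vep\|\nabla\beta\|\le\|\CL u\|^2+\|\nabla\beta\|^2+12\vep^2 .
\]
Therefore $(1-\vep)\|\beta\|^2\le3\|\CL u\|^2+14\vep^2$. Let $i\to\infty$ and apply Fatou's lemma.
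\end{proof}

\begin{thm}\label{thm:gap}
Assume that $\|F_E\|\le\vep$. If $q(E)<\frac1{50}$, then $q(E)\le36\vep$.
\end{thm}

\begin{proof}
For $b>0$ put $T_b(u)=u/\max\{b,|u|\}$. Then
\begin{equation}\label{eq:trunc}
|T_b(u)|\le1,\qquad|\nabla T_b(u)|\le b^{-1}|\nabla u|,\qquad1-|T_b(u)|\le b^{-1}\big|b-|u|\big| .
\end{equation}
We regard $\CL$ as the self-adjoint operator defined by the form $\|\nabla u\|^2$ on $W^{1,2}(\nu;E)$.
The map $T_1$ is the projection of $L^2(\nu;E)$ onto the closed convex set $\{|u|\le1\}$, and it does not
increase the form. Hence $e^{-s\CL}$ preserves this set \cite[Theorem 2.2]{Ouh05}.

Choose $u$ with $|u|\le1$ and $\|\nabla u\|+\|1-|u|\|\le\frac1{50}$. Put $u_s=e^{-s\CL}u$ and
$\mathcal E(s)=\|\nabla u_s\|^2$. For $s>0$ the section $u_s$ is smooth and $|u_s|\le1$. By
Lemma \ref{lem:bochner},
\[
\mathcal E'=-2\|\CL u_s\|^2\le-\tfrac12(\mathcal E-20\vep^2),
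\qquad\text{so}\qquad
\mathcal E(s)\le e^{-s/2}\mathcal E(0)+20\vep^2 .
\]
Take $s=4\log(1/\vep)$. Then $\mathcal E(s)\le21\vep^2$, and
\[
\|u_s\|^2=\|u\|^2-2\int_0^s\mathcal E
\ge\Big(\frac{49}{50}\Big)^2-\frac4{2500}-160\,\vep^2\log\frac1\vep\ge\frac9{10}.
\]
Let $b=\int|u_s|\,d\nu$. By (G2) and Kato's inequality, $\||u_s|-b\|^2\le147\vep^2$. In particular
$b^2\ge\frac9{10}-147\vep^2\ge\frac14$. Using $T_b(u_s)$ in the definition of $q(E)$, we get
$q(E)\le2(5\vep+13\vep)$ from \eqref{eq:trunc}.
\end{proof}

\begin{cor}\label{cor:powers}
If $q(E)<\frac1{100}$ and $j$ is a positive integer with $j\|F_E\|\le\vep$, then $q(E^j)\le36\vep$.
\end{cor}

\begin{proof}
We have $q(E^0)=0$. Suppose that $1\le i\le j$ and $q(E^{i-1})\le36\vep$. Then
$q(E^i)<36\vep+\frac1{100}<\frac1{50}$ by \eqref{eq:subadd}, and $\|F_{E^i}\|\le\vep$.
Theorem \ref{thm:gap} gives $q(E^i)\le36\vep$.
\end{proof}

\subsection{The initial section}

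We return to cases (A) and (B).

\begin{thm}\label{thm:seed}
There are a positive integer $m\le C/\kappa$ and a locally Lipschitz section $\sigma$ of $L^m$ such that
\begin{equation}\label{eq:seed}
0\le1-|\sigma|\le C\kappa^{-3/2}d,\qquad|\nabla\sigma|\le C\kappa^{-3/2}(1+d).
\end{equation}
In case (B) one can take $m=1$.
\end{thm}

\begin{proof}
In case (B) take $\sigma=e^{r^2/4}$. Then $|\sigma|=1$ and $|\nabla\sigma|=r/2\le(1+d)/2$.

In case (A), let $P\to M$ be the unit circle bundle of $L^{-1}$, with connection form $\vartheta$ and
metric $g+\vartheta^2$. It is complete and its fibers have length $2\pi$. The form $d\vartheta=\pm\omega$ comes
from a parallel form on $M$. So by O'Neill's formulas, the Ricci tensor of $P$ is $\Ric-\frac12g$ on
horizontal vectors, is $n/2$ on the unit vertical vector, and has no mixed terms. Thus $\Ric_P\ge-\frac32$.

Let $O$ be the fiber over $p$, fix $\hat p\in O$, and put
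\[
\varphi=d_P(\hat p,\cdot),\qquad D=\max_O\varphi\in(0,\pi].
\]
Lifting geodesics horizontally, we see that the preimage of $B(p,D)$ lies in $B_P(\hat p,2D)$. By
\eqref{eq:BG} and volume comparison on $P$,
\[
c\,\kappa D^{2n}\le2\pi V(D)\le\Vol B_P(\hat p,2D)\le CD^{2n+1}.
\]
Hence $D\ge c\kappa$.

Again by volume comparison, $O$ is covered by at most $C$ balls of radius $D/4$ centered on $O$. The
circle acts on $P$ by isometries, so all such balls meet $O$ in sets of the same Haar measure, and this
measure is at least $c$. On the ball centered at $\hat p$ we have $\varphi\le D/4$. On the ball centered at a
maximum point of $\varphi|_O$ we have $\varphi\ge3D/4$. So the variance of $\varphi|_O$ is at least $c_1D^2$
for some computable $c_1=c_1(n)>0$. Since $\varphi|_O$ is $1$-Lipschitz, its Fourier coefficients satisfy
\[
\sum_{m\ne0}|a_m|^2\ge c_1D^2,\qquad\sum_mm^2|a_m|^2\le1 .
\]
The terms with $|m|>(2/c_1)^{1/2}D^{-1}$ contribute at most $c_1D^2/2$ to the first sum. As
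$|a_{-m}|=|a_m|$, there is an integer $m$ with
\[
1\le m\le C/D\le C/\kappa,\qquad|a_m|^2\ge cD^3\ge c\kappa^3 .
\]

The $m$-th Fourier component of $\varphi$ along the fibers is a $1$-Lipschitz equivariant function on $P$.
It defines a section $\varphi_m$ of $L^m$ with $|\nabla\varphi_m|\le1$ and $|\varphi_m(p)|=|a_m|$. Let
$\sigma=T_{|a_m|}(\varphi_m)$. By \eqref{eq:trunc} we have $|\sigma|\le1$, $|\sigma(p)|=1$ and
$|\nabla\sigma|\le C\kappa^{-3/2}$. This implies \eqref{eq:seed}.
\end{proof}

\section{Partial $C^0$-estimates}\label{sec:proofs}

\subsection{Peak sections}

We fix $m$ and $\sigma$ as in Theorem \ref{thm:seed}. We first show that at a conical scale, the heat
kernel is close to the density of a holomorphic section.

\begin{thm}\label{thm:peak}
Let $0<\vep\le10^{-4}$, and let $k=jm$ with $j\ge C(\kappa^{-3}+\vep^{-1})$. Assume that
$e(t)\le\vep^2/16$ for some $t$ in the interval
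\[
I_j:=\Big[\frac1{2(j+1)m},\ \frac1{2jm}\Big].
\]
Then there is a holomorphic section $s$ of $L^k$ with
\begin{equation}\label{eq:peak}
\int\big(|s|-\sqrt{H_t}\big)^2dV\le C\vep^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:value}
\rho_k(p)\ge\big(1-C\vep^{1/(n+1)}\big)\Big(\frac k{2\pi}\Big)^n .
\end{equation}
\end{thm}

\begin{proof}
{\it Step 1: the hypotheses of the gap theorem.}
Put $\gamma=kg$, $f=f_t$ and $\nu=\nu_t$. The number $\mu=(2kt)^{-1}$ lies in $[1,1+1/j]$, and
\[
k^{-1}\Hess f-g=\mu\,(2t\Hess f-g)+(\mu-1)g .
\]
The $g$-norm of the left side is the $\gamma$-norm of $\Hess f-\gamma$. So in the notation of
Section \ref{sec:gap},
\[
\|\Hess f-\gamma\|\le\frac\vep2+\frac{\sqrt{2n}}j\le\vep .
\]
Also $\Ric\ge-k^{-1}\gamma\ge-\vep\gamma$. This proves (G1). Since $kt\le1$, Theorem \ref{thm:heat}(3) gives
(G2). Lemma \ref{lem:cutoff} and the boundedness of $H_t$ give (G3).

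{\it Step 2: an almost parallel section.}
Let $E$ be the holomorphic line bundle $L^m$ with the metric $h^me^{f/j}$ and its Chern connection
$\nabla^E=\nabla+j^{-1}\partial f$. Its curvature is $j^{-1}(k\omega-\ddb f)$. With $T=\Hess f-\gamma$ we have
\[
(\ddb f-k\omega)(Y,Z)=\tfrac12\big(T(JY,Z)-T(Y,JZ)\big).
\]
Hence $j\|F_E\|\le\|T\|\le\vep$.

Consider the section $u_0=e^{-f/2j}\sigma$ of $E$. We have $|u_0|_E=|\sigma|$ and
\[
\nabla^Eu_0=e^{-f/2j}\Big(\nabla\sigma+\frac1{2j}(\partial f-\bar\partial f)\,\sigma\Big).
\]
Passing from $g$ to $\gamma$ multiplies the norm of a $1$-form by $k^{-1/2}$. Since
$\frac14\le kt\le\frac12$, the bounds \eqref{eq:seed} and \eqref{eq:moments} give
\[
q(E)\le C\kappa^{-3/2}k^{-1/2}+\frac Cj<\frac1{100},
\]
provided that the constant in the lower bound for $j$ is large enough. By Corollary \ref{cor:powers},
there is a section $u$ of $E^j$ with $|u|\le1$ and
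\begin{equation}\label{eq:u}
\|\nabla u\|+\big\|1-|u|\big\|\le37\vep .
\end{equation}

{\it Step 3: the holomorphic section.}
The bundle $E^j$ is $L^k$ with the metric $h^kH_t^{-1}$, and the $(0,1)$-part of its connection is
$\bar\partial$. Since $d\nu=H_t\,dV$, inequality \eqref{eq:u} implies, in terms of $h^k$ and $g$, that
\[
k^{-1}\int|\bar\partial u|^2dV\le C\vep^2,\qquad\int\big(|u|-\sqrt{H_t}\big)^2dV\le C\vep^2 .
\]
By Theorem \ref{thm:hormander} there is $v$ with $\bar\partial v=\bar\partial u$ and $\int|v|^2dV\le C\vep^2$.
The section $s=u-v$ is holomorphic and satisfies \eqref{eq:peak}. In particular
$\int|s|^2dV\le1+C\vep$.

{\it Step 4: the value at $p$.}
Put $\eta=\vep^{1/(n+1)}$. We may assume that $\eta\le\frac1{20}$, since otherwise \eqref{eq:value} is
trivial. Let $w=|s|-\sqrt{H_t}$ and $V_0=V(k^{-1/2})$. By Lemma \ref{lem:moser} and
Theorem \ref{thm:heat}(1),(2), we have $|\nabla w|\le Ck^{1/2}V_0^{-1/2}$ on $B(p,k^{-1/2}/20)$.
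Compare $w(p)$ with the average of $w$ over $B(p,\eta k^{-1/2})$. This ball has volume at least
$c\,\eta^{2n}V_0$, so \eqref{eq:peak} gives
\[
|w(p)|\le C\big(\eta+\vep\eta^{-n}\big)V_0^{-1/2}\le C\eta\sqrt{H_t(p)} .
\]
The last inequality uses the lower bound in Theorem \ref{thm:heat}(1). Hence
$\rho_k(p)\ge(1-C\eta)H_t(p)$. Since $t\le1/2k\le\vep$, Theorem \ref{thm:heat}(4) now gives \eqref{eq:value}.
\end{proof}

\subsection{Polarized manifolds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove \eqref{eq:main} in both cases (A) and (B). Choose $\vep=c\,\delta^{n+1}\le10^{-4}$ so that the
right side of \eqref{eq:value} is at least $(1-\delta)(k/2\pi)^n$. Let $j_0=C(\kappa^{-3}+\vep^{-1})$ be the
bound in Theorem \ref{thm:peak}.

If $j\in Z_\delta$ and $j\ge j_0$, then $e(t)>\vep^2/16$ on all of $I_j$. The intervals $I_j\subset(0,1]$ have
disjoint interiors, and $\int_{I_j}dt/t=\log(1+1/j)\ge1/2j$. By Lemma \ref{lem:entropy},
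\[
\sum_{j\in Z_\delta}\frac1j\le1+\log j_0+\frac{32}{\vep^2}\int_0^1e(t)\,\frac{dt}t
\le C\delta^{-2n-2}\log\frac1\kappa .
\]
For the last assertion take $\delta=\frac12$. Since $\sum_{j\le J}1/j>\log J$, some $j\le\kappa^{-C}$ does
not belong to $Z_{1/2}$. We take $k=jm$.
\end{proof}

\begin{lem}\label{lem:sums}
Let $\ell$ be a positive integer, and let $Z$ be a set of positive integers with
$\sum_{a\in Z}1/a\le\ell/8$. Then every integer $j\ge4\cdot8^\ell$ is a sum of at most $2\cdot8^\ell$
positive integers outside $Z$.
\end{lem}

\begin{proof}
Suppose that $y\ge4$ is not a sum of two positive integers outside $Z$. The interval $[y/4,3y/4]$ contains
at least $y/4$ integers. By the symmetry $a\mapsto y-a$, at least half of them lie in $Z$. Their reciprocals
add up to at least $1/8$.

For $0\le i\le\ell$ let $x_i=\lfloor j/8^i\rfloor\ge4$. If $y\in\{x_i,x_i+1\}$, then
$[y/4,3y/4]\subset[x_i/4,x_i]$. The $\ell+1$ intervals $[x_i/4,x_i]$ are disjoint. Hence for some $i$, both
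$x_i$ and $x_i+1$ are sums of two positive integers outside $Z$. Finally, $j$ is a sum of $8^i$ numbers,
each equal to $x_i$ or $x_i+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
Fix $p\in X$, and let $m$ and $Z=Z_{1/2}$ be given by Theorem \ref{thm:main}. By assumption $m$ divides $k$.
Apply Lemma \ref{lem:sums} to $k/m$, with $\ell\le C\log(1/\kappa)$. We obtain
\[
k=k_1+\dots+k_Q,\qquad Q\le\kappa^{-C},\qquad\rho_{k_i}(p)\ge c\,k_i^n ,
\]
and we may assume that $k_1\ge k/Q$. Choose $s_i\in H^0(X,L^{k_i})$ of $L^2$-norm one with
$|s_i(p)|^2\ge c\,k_i^n$. Lemma \ref{lem:moser}, applied at every point, gives
$\sup|s_i|^2\le C\kappa^{-1}k_i^n$. Testing with the product $s_1\cdots s_Q$, we get
\[
\rho_k(p)\ge|s_1(p)|^2\prod_{i\ge2}\frac{|s_i(p)|^2}{\sup|s_i|^2}
\ge(c\kappa)^Q\Big(\frac kQ\Big)^n\ge\exp(-\kappa^{-C})\,k^n .
\]

In the Fano case, the diameter is at most $C\tau^{-1/2}$ by Myers' theorem, and
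$\Vol(X)\ge(2\pi)^n/n!$ because $(-K_X)^n$ is a positive integer. Volume comparison gives
$\Vol B(x,1)\ge c\,\tau^n$ for every $x$.
\end{proof}

\subsection{Fano cones}

We now work in case (B). Here $m=1$ and $c\,\theta\le\kappa$.

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Decompose holomorphic functions under the compact torus generated by the Reeb vector. The spaces $R_\lam$
are mutually orthogonal, and they span a dense subspace of the holomorphic functions in
$L^2(e^{-kr^2/2}dV)$. For $\phi\in R_\lam$ we have
\[
\int_M|\phi|^2e^{-kr^2/2}dV=\frac12\Big(\frac2k\Big)^{\lam+n}\Gamma(\lam+n)\int_S|\phi|^2 .
\]
Therefore, for every real $k>0$,
\begin{equation}\label{eq:expansion}
\rho_k(p)=k\sum_\lam\Pi_\lam(p)\,G_\lam(k/2),\qquad
G_\lam(x):=\frac{x^{\lam+n-1}e^{-x}}{\Gamma(\lam+n)} .
\end{equation}
Directly from the definition,
\[
G_\lam(x)\le e^{-x/7}G_\lam(2x)\ \ \text{if }\lam>2x,\qquad
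G_\lam(x)\le2^ne^{-x/7}G_\lam(x/2)\ \ \text{if }\lam<x/2 .
\]
So for $k\ge2$, by Lemma \ref{lem:moser}, the terms of \eqref{eq:expansion} with $\lam\notin[k/4,k]$
contribute at most
\[
Ce^{-k/14}\big(\rho_{2k}(p)+\rho_{k/2}(p)\big)\le C\theta^{-1}e^{-k/14}k^n .
\]
This is at most $\frac14(k/2\pi)^n$ once $k\ge K_0:=C\log(2/\theta)$.

If more than half of the integers in a dyadic interval $[K,2K)$ belong to $Z_{1/2}$, then they contribute
at least $\frac14$ to the sum in \eqref{eq:main}. This happens for at most $C\log(2/\theta)$ dyadic intervals.
Hence there is a power of two $K$ with $K_0\le K\le(2/\theta)^C$ such that at least $K/2$ integers
$k\in[K,2K)$ lie outside $Z_{1/2}$. For each of them,
\[
\sum_{K/4\le\lam\le2K}\Pi_\lam(p)\,G_\lam(k/2)\ge c\,K^{n-1}.
\]
The function $G_\lam$ is a unimodal probability density bounded by $1$, so $\sum_{k\ge1}G_\lam(k/2)\le3$.
Summing the last inequality over $k$ proves the theorem.
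\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generation}]
By Theorem \ref{thm:cone} there is $1\le\Lambda\le(2/\theta)^C$ such that a homogeneous basis $\{\phi_i\}$
of $\bigoplus_{0<\lam\le\Lambda}R_\lam$ has no common zero on $S$. Let $\fa\subset R$ be the ideal it
generates. On $\{r\le1\}$, the function $\max_i|\phi_i|$ is at least a positive multiple of $r^\Lambda$.

Let $\phi\in R_\lam$ with $\lam\ge n\Lambda$. Near the vertex we have $|\phi|=O(\max_i|\phi_i|^n)$, so
$\phi$ lies in the integral closure of $\fa^n$ in the local ring of the vertex. The vertex is a klt, hence
rational, singularity \cite{vC11,DS17}. The Brian\c{c}on--Skoda theorem of Lipman and Teissier
\cite[Theorem 2.1]{LT81} states that $\overline{\fa^n}\subset\fa$ for every ideal of an $n$-dimensional
rational singularity. By homogeneity it follows that $\phi=\sum_i\phi_i\psi_i$, where each $\psi_i\in R$ is
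homogeneous of weight less than $\lam$. The set of weights is discrete. So by induction $R$ is generated by
\[
R_{\le x}:=\bigoplus_{\lam\le x}R_\lam,\qquad x=n\Lambda .
\]

It remains to bound $\dim R_{\le x}$. Let $\phi\in R_{\le x}$ and $p\in S$. We apply the mean value
inequality to the subharmonic function $|\phi|^2$ on $B(p,1/10x)$, and then use the orthogonality of the
$R_\lam$ on each level set of $r$. This gives
\[
|\phi(p)|^2\le C\theta^{-1}x^{2n}\int_{|r-1|\le1/10x}|\phi|^2dV\le C\theta^{-1}x^{2n-1}\int_S|\phi|^2 .
\]
Thus $\sum_{\lam\le x}\Pi_\lam\le C\theta^{-1}x^{2n-1}$ on $S$. Integrating over $S$, we conclude that
$\dim R_{\le x}\le Cx^{2n-1}\le(2/\theta)^C$.
\end{proof}

\end{document}
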